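\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[unicode=true]{hyperref}

\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{Question}{Question}


\begin{document}

\title[Cohomological dimension two and free subgroups]{Pro-$p$ groups of cohomological dimension two without free subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

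\begin{abstract}
For every prime $p$ we construct finitely generated non-soluble pro-$p$ groups of cohomological dimension $2$ in which every closed subgroup is open or procyclic. Every finite $p$-group is a quotient of such a group. In particular, a non-soluble pro-$p$ group of cohomological dimension $2$ need not contain a non-abelian free pro-$p$ subgroup, which answers a question of O.~V.~Mel'nikov.
\end{abstract}

\maketitle

\section{Introduction}

A pro-$p$ group $G$ has \emph{cohomological dimension} at most $n$ if $H^{n+1}(G,\F_p)=0$. The groups of dimension at most $1$ are the free pro-$p$ groups. Dimension $2$ is much richer: it is the dimension of the infinite Demushkin groups and of the non-free mild and free-by-$\Z_p$ groups. Every closed subgroup of a group of dimension $2$ has a free relation module, and one may expect such a group to retain some of the features of a free group.

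A natural feature to test is the existence of non-abelian free pro-$p$ subgroups. E.~Zelmanov proved that Golod--Shafarevich pro-$p$ groups contain such subgroups \cite{Ze00}. C.~Quadrelli showed that, for odd $p$, a Bloch--Kato pro-$p$ group either contains one or is metabelian \cite{Qu14}, and free subgroups of many mild groups were found by Quadrelli, I.~Snopce and M.~Vannacci \cite{QSV22}. For arbitrary pro-$p$ groups there is no alternative of this kind, since pro-$p$ groups that are linear over a local field have no non-abelian free pro-$p$ subgroups \cite{BL99}. However, the $p$-adic analytic pro-$p$ groups of cohomological dimension $2$ are soluble. O.~V.~Mel'nikov asked in \cite[Problem 13.35]{Kou} whether every non-soluble pro-$p$ group of cohomological dimension $2$ contains a non-abelian free pro-$p$ subgroup.

In this paper we show that the answer is negative for every prime. We write $\Phi^n(G)$ for the $n$-th iterated Frattini subgroup of $G$ and $\amalg$ for the free pro-$p$ product.

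\begin{thm}\label{main}
Let $\Gamma$ be a finitely generated pro-$p$ group that maps onto $C_{p^2}\amalg C_{p^2}$, and let $n\ge 1$. Then there are $2^{\aleph_0}$ pairwise non-isomorphic finitely generated pro-$p$ groups $G$ with $G/\Phi^n(G)\cong\Gamma/\Phi^n(\Gamma)$ such that:
\begin{enumerate}[label=\upshape(\arabic*)]
\item $\cd G=2$ and $G$ is not virtually soluble;
\item every closed subgroup of $G$ is open or procyclic.
\end{enumerate}
\end{thm}

We may take for $\Gamma$ a free pro-$p$ group of any finite rank $d\ge2$. This gives the answer to Mel'nikov's question.

\begin{cor}\label{cor-melnikov}
For every prime $p$ there is a $2$-generated non-soluble pro-$p$ group of cohomological dimension $2$ that has no non-abelian free pro-$p$ subgroup.
\end{cor}

Recall that a pro-$p$ group is \emph{Noetherian} if all its closed subgroups are finitely generated. A.~Lubotzky and A.~Mann asked whether such a group must be $p$-adic analytic \cite{LM87}. The next consequence shows that this fails even in cohomological dimension $2$ (see also Remark~\ref{rem-ambi}).

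\begin{cor}\label{cor-noetherian}
Every finite $p$-group is a quotient of a Noetherian, hereditarily just infinite pro-$p$ group of cohomological dimension $2$ which is not $p$-adic analytic.
\end{cor}

Our construction gives no control over the number of relations, and the following case remains open.

\begin{Question}
Does every finitely presented non-soluble pro-$p$ group of cohomological dimension $2$ contain a non-abelian free pro-$p$ subgroup?
\end{Question}

We now outline the proof, comparing it with the closest earlier construction, due to M.~Ershov and A.~Jaikin-Zapirain \cite{EJ13}. They obtain residually finite analogues of Tarski monsters by making the finitely generated subgroups of an abstract group finite or of finite index, one at a time, while preserving positive weighted deficiency in a subgroup of finite index. They also construct hereditarily just infinite quotients of pro-$p$ groups of positive weighted deficiency. We too preserve a largeness property along an inductive process, but there are two differences. A pro-$p$ group has uncountably many subgroups, so we have to treat a whole compact family at each step. Moreover, we have to control $H^3$, and for this we perturb the relations already imposed instead of only adding new ones.

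Section~\ref{sec-setup} introduces these perturbations, called \emph{deformations}, and the largeness property, which is the existence of a \emph{chart}. Roughly speaking, a chart is a homomorphism from an open subgroup whose conjugates are independent.

Our main tool is proved in Section~\ref{sec-deform}. A group with a chart in $C_{p^2}\amalg C_{p^2}$ has arbitrarily fine deformations with a chart in an almost arbitrary group $T$, and the new chart can be made to lift a given finite quotient. The proof spreads the layers of $T$ along a module over $\F_p[\![\Z_p]\!]$. We rescale a filtration by powers of a parameter so that a unipotent action becomes trivial modulo that parameter. This is a Rees construction, of the kind used by Jaikin-Zapirain and H.~Souza for free-by-$\Z_p$ pro-$p$ groups in \cite[Section 5]{JS24}.

In Section~\ref{sec-cd} we use this tool to kill $H^3$. In Section~\ref{sec-covers} we construct a suitable group $T$, and in Section~\ref{sec-open} we use it twice to make open all the subgroups that are non-cyclic in a given finite quotient. Section~\ref{sec-proof} contains the passage to the limit and the proofs of the corollaries.

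\section{The setup}\label{sec-setup}

\subsection{General notation}
The prime $p$ is fixed. Subgroups are closed, homomorphisms are continuous and generation is topological. We write $x^g=g^{-1}xg$ and $[x,y]=x^{-1}x^y$, and iterated commutators are left-normed. The lower central and derived series of $G$ are $\gamma_n(G)$ and $G^{(n)}$; primes never denote derived subgroups. The normal core of a subgroup $V$ is $V^\circ$. For the basic theory of pro-$p$ groups we refer to \cite{RZ10}.

Throughout the paper
\[T_0=C_{p^2}\amalg C_{p^2}.\]
If $C$ is an open normal subgroup of $T_0$, then so is $[C,T_0]$. Indeed, $T_0/[C,T_0]$ is central-by-finite, so its commutator subgroup is finite by Schur's theorem, and its abelianization is finite too.

\subsection{Deformations}

\begin{defn}
Let $U$ be an open normal subgroup of a finitely generated pro-$p$ group $\Gamma$. Consider a pro-$p$ group $\Gamma'$ with an epimorphism $\Gamma'\to\Gamma/\Phi(U)$. For $U\le V\le\Gamma$, denote by $V'$ the preimage of $V/\Phi(U)$ in $\Gamma'$. We say that $\Gamma'$ is a \emph{$U$-deformation} of $\Gamma$ if the kernel of the epimorphism is contained in $\Phi(U')$.
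\end{defn}

The kernel is then equal to $\Phi(U')$. Thus $\Gamma'/\Phi(U')=\Gamma/\Phi(U)$, the group $\Gamma'$ is finitely generated, and $V'/\Phi(V')=V/\Phi(V)$ for $V\ge U$. In particular, if $U\le\Phi^n(\Gamma)$, then $\Gamma'/\Phi^n(\Gamma')=\Gamma/\Phi^n(\Gamma)$.

The quotient of $\Gamma$ by a normal subgroup contained in $\Phi(U)$ is a $U$-deformation. A $U$-deformation is a $U_0$-deformation for every open normal $U_0\ge U$, and a $U'$-deformation of $\Gamma'$ is a $U$-deformation of $\Gamma$.

\begin{lem}\label{lem-limit}
For $i\ge1$, let $\Gamma_{i+1}$ be a $U_i$-deformation of $\Gamma_i$, and assume that $U_{i+1}\le\Phi(U_i')$. Then $G=\varprojlim\Gamma_i/\Phi(U_i)$ is a $U_i$-deformation of $\Gamma_i$ for every $i$, and every finite quotient of $G$ factors through some $\Gamma_i/U_i$.
\end{lem}

\begin{proof}
For $k\ge i$ the finite group $\Gamma_k/\Phi(U_k)$ is a $U_i$-deformation of $\Gamma_i$, and this property passes to the limit. The last claim holds because $\Gamma_{i+1}/U_{i+1}$ maps onto $\Gamma_i/\Phi(U_i)$.
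\end{proof}

The set of subgroups of $\Gamma$ is the inverse limit of the sets of subgroups of its finite quotients, so it is a compact space. For an open normal subgroup $N$ we denote by $\cH(\Gamma,N)$ the set of subgroups whose image in $\Gamma/N$ is not cyclic. It is closed and invariant under conjugation.

\begin{lem}\label{lem-robust}
Assume that $\Gamma$ is finitely generated and that all members of $\cH(\Gamma,N)$ are open. Then they contain a common open normal subgroup $U\le N$. For every $U$-deformation $\Gamma'$, all members of $\cH(\Gamma',N')$ contain $U'$.
\end{lem}

\begin{proof}
An open subgroup $H$ is determined by its image in $\Gamma/\Phi(H^\circ)$, so it is an isolated point. Hence $\cH(\Gamma,N)$ is finite and $U$ exists. If $H\in\cH(\Gamma',N')$, then its image in $\Gamma/\Phi(U)$ contains $U/\Phi(U)$. Thus $(H\cap U')\Phi(U')=U'$, and so $U'\le H$.
\end{proof}

\subsection{Charts and induced extensions}
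Let $V$ be an open subgroup of a pro-$p$ group $\Gamma$, put $\Omega=\Gamma/V$, and fix a transversal containing $1$. A homomorphism $\phi\colon V\to T$ induces the Kaloujnine--Krasner homomorphism
\[\widehat\phi\colon\Gamma\to T\wr\Sym(\Omega)=T^\Omega\rtimes\Sym(\Omega),\]
whose kernel is $(\ker\phi)^\circ$. For $x\in V^\circ$ and $g\in\Gamma$ we write $\phi_g(x)=\phi(x^g)$. The coordinates of $\widehat\phi(x)\in T^\Omega$ are the $\phi_g(x)$ with $g$ in the transversal. The one with $g=1$ will be called the first coordinate.

\begin{defn}
Let $K$ be a normal subgroup of a pro-$p$ group $T$. A \emph{$(T,K)$-chart} of $\Gamma$ is a triple $(V,\phi,B)$, where $V$ and $\phi$ are as above and $B\le V^\circ$ is a normal subgroup of $\Gamma$ with $\widehat\phi(B)=K^\Omega$. We call $V$ the \emph{domain} and $B$ the \emph{support}. A \emph{$T_0$-chart} is a $(T_0,K)$-chart with $K$ open.
\end{defn}

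We will use three operations on a $(T,K)$-chart $(V,\phi,B)$.

\emph{Shrinking.} Let $N$ be open and normal in $\Gamma$. Then $\widehat\phi(B\cap N)$ contains $K_1^\Omega$ for some $K_1$ that is open in $K$ and normal in $T$. Replacing $B$ by $B\cap N\cap\widehat\phi^{-1}(K_1^\Omega)$ gives a $(T,K_1)$-chart. So the support of a $T_0$-chart can be assumed to lie in any given open subgroup.

\emph{Composition.} If $(W,\psi,C)$ is a $(T_1,K_1)$-chart of $T$ with $C\le K$, then
\[\bigl(\phi^{-1}(W),\ \psi\phi,\ B\cap\widehat\phi^{-1}(C^\Omega)\bigr)\]
is a $(T_1,K_1)$-chart of $\Gamma$. This holds because $\phi$ embeds $V/\phi^{-1}(W)$ into $T/W$.

\emph{Transport.} The chart passes to the quotient of $\Gamma$ by any normal subgroup contained in $\ker\widehat\phi$, and it pulls back along any epimorphism onto $\Gamma$.

New charts come from induced extensions (cf.\ \cite{GK84}). Let $P\to\overline P$ be an epimorphism of pro-$p$ groups with kernel $J$, and let $\overline\psi\colon V\to\overline P$ be a homomorphism. The \emph{induced extension} $\Gamma^*$ is the fibre product of $\Gamma$ and $P\wr\Sym(\Omega)$ over $\overline P\wr\Sym(\Omega)$. It is an extension of $\Gamma$ by $J^\Omega$. On the preimage $V^*$ of $V$, the first coordinate is a homomorphism $\psi^*\colon V^*\to P$ lifting $\overline\psi$. For a suitable transversal, $\widehat{\psi^*}$ is the projection of $\Gamma^*$ to $P\wr\Sym(\Omega)$. Hence $(V^*,\psi^*,J^\Omega)$ is a $(P,J)$-chart of $\Gamma^*$.

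\subsection{Lamplighter charts}
Let $\Lambda=\F_p[\![t]\!]$ and $L_m=\Lambda^m\rtimes\langle\sigma\rangle$, where $\langle\sigma\rangle\cong\Z_p$ and $\sigma$ acts as multiplication by $1+t$. The group $L_m$ is generated by $m+1$ elements.

\begin{lem}\label{lem-lamp}
Let $(V,\phi,B)$ be a $T_0$-chart of $\Gamma$ and $m\ge1$. Then, for some $s$, the group $\Gamma$ has an $(L_m,t^s\Lambda^m)$-chart $(V_m,\phi_m,B_m)$ such that $V^{(2)}\le V_m\le V$, $B_m\le B$, $\ker\phi\le\ker\phi_m$ and $\phi_m(V_m)$ is open in $L_m$.
\end{lem}

\begin{proof}
Let $K$ be an open normal subgroup of $T_0$. By composition, it is enough to find an $(L_m,t^s\Lambda^m)$-chart $(W,\psi,C)$ of $T_0$ with $T_0^{(2)}\le W$, $C\le K$ and $\psi$ surjective.

The group $R=[T_0,T_0]$ is free of rank $(p^2-1)^2$. Put $W=[R,R]R^{p^k}$, with $k$ so large that $W$ has rank greater than $m$, and let $S=T_0/W$. Then $W$ is the pro-$p$ completion of the fundamental group of a finite graph on which $S$ acts. The edges form one regular orbit and there are $2|S|/p^2\le|S|/2$ vertices. So the first homology of the graph has rank at least $1+|S|/2$. By the Lefschetz formula, an element $1\ne g\in S$ acts on it with trace $1-f$, where $0\le f\le|S|/2$ is the number of fixed vertices. Therefore $g$ does not act as a scalar.

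The $\Q_p$-vector space of characters $W\to\Q_p$ is not a finite union of proper subspaces. Hence there is an epimorphism $\tau\colon W\to\Z_p$ such that $\tau_g$ is not proportional to $\tau$ for any $g\notin W$. Since $W$ is free of rank greater than $m$, we can lift $\tau$ to an epimorphism $\psi\colon W\to L_m$.

Put $C_1=K\cap W$. The group $\widehat\psi([C_1,C_1])$ lies in $(\Lambda^m)^S$, and its first coordinate is open in $\Lambda^m$. For each $g\ne1$ in the transversal choose $w_g\in C_1$ with $\tau_g(w_g)=0\ne\tau(w_g)$. On $(\Lambda^m)^S$, taking the commutator with $w_g$ multiplies each coordinate by an element of $\Lambda$. This element is zero for the coordinate $g$ and non-zero for the first one. Doing this for all $g$ in turn, we see that $\widehat\psi(C_1)$ contains an open subgroup of the first factor $\Lambda^m$. As $C_1$ is normal, $\widehat\psi(C_1)$ contains $(t^s\Lambda^m)^S$ for some $s$. We take for $C$ its preimage in $C_1$.
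\end{proof}

\section{Deformations with a prescribed chart}\label{sec-deform}

In this section $T$ is a pro-$p$ group with open normal subgroups $T_1\ge K_1\ne1$ such that $K=[K_1,K_1]$ is open. We put $E=T/T_1$ and $m=\log_p|T_1:K|$. Our goal is the following result.

\begin{prop}\label{prop-deform}
Let $\Gamma$ be a finitely generated pro-$p$ group with a $T_0$-chart $(V,\phi,B)$. Let $U_1\le U\le V$ be such that $U_1$ and $U$ are open and normal in $\Gamma$, $V/U=E$ and $B\le\Phi(U_1)$. Then there are an epimorphism $\Gamma'\to\Gamma/B$, making $\Gamma'$ a $U_1$-deformation of $\Gamma$, and a $(T,K)$-chart $(W,\psi,B')$ of $\Gamma'$ with the following properties.
\begin{enumerate}[label=\upshape(\alph*)]
\item The support $B'$ lies in the kernel of $\Gamma'\to\Gamma/B$.
\item We have $(V')^{(3)}\le W\le V'$, and $\psi$ lifts the natural map $W\to V'/U'=E$.
\item Let $U_1\le Y\le U$, and let $H\le Y'$ be a subgroup that maps onto the quotient $\phi(Y)/\Phi(\phi(Y))$ of $Y'/\Phi(Y')=Y/\Phi(Y)$. Then
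\[B'\le H\cdot\bigcap_{v\in V'}(\ker\psi)^v.\]
\end{enumerate}
\end{prop}

The proof rests on a lemma about periodic functions. If $q$ is a power of $p$, we identify $T^{\Z/q}$ with the group of $q$-periodic functions $\Z\to T$, on which $\sigma$ acts by translation. We let $\sigma$ act trivially on $E$, and as $1+t$ on $\Lambda$-modules.

\begin{lem}\label{lem-periodic}
Let $s,j\ge0$. There are a power $q$ of $p$, a $\sigma$-invariant subgroup $\cP\le T^{\Z/q}$ whose elements are constant modulo $T_1$, a finite $\Lambda$-module $\cN$ generated by $m$ elements, and a $\sigma$-equivariant epimorphism
\[\cP\to E\times\cN\]
whose first component is the constant value modulo $T_1$, such that its kernel $J$ and the preimage $X$ of $1\times t^s\cN$ satisfy
\[K^{\Z/q}\le J\le[X,X]\,[X,\sigma^{p^j}].\]
\end{lem}

Here $[X,\sigma^{p^j}]$ is the subgroup generated by the elements $[x,\sigma^{p^j}]$ with $x\in X$.

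\begin{proof}
Choose a descending chain of normal subgroups of $T$ from $T_1$ to $K$ with non-trivial abelian factors, the last factor being $K_1/K$. For each member $T_*$ of the chain we first construct data as in the statement for the finite group $S=T/T_*$. We require that $q\ge s+p^j$, that $\cN$ be generated by $\log_p|T_1:T_*|$ elements, and that $J\le[X,\sigma^{p^j}]$. For $S=E$ we take the constant functions and $\cN=0$.

Assume that we have $q,\cP,\cN,J,X$ for $S$. Let $\widetilde S\to S$ be the next quotient, with abelian kernel $A$ of order $p^\ell$. Choose a series $A=A_1>\dots>A_{\ell+1}=0$ of normal subgroups of $\widetilde S$ with factors of order $p$. Put
\[r=p^{2\ell},\qquad q_1=rq,\qquad\nabla=\sigma^q-1,\qquad\cF_i=A_i^{\Z/q_1},\qquad\cA=\sum_{i=1}^\ell\nabla^{\ell-i}\cF_i.\]
Let $\widetilde\cP$ be the group of all $q$-periodic functions $\Z\to\widetilde S$ that lift an element of $\cP$. Its conjugation action on $\cF_1$ commutes with $\nabla$ and is trivial on each $\cF_i/\cF_{i+1}$. Since $\nabla^{\ell-i}\cF_{i+1}\le\nabla\cA$ for all $i$, we obtain
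\[[\cA,\widetilde\cP]\le\nabla\cA,\qquad p\cA\le\nabla\cA.\]
For the same reason, $\cA/\nabla\cA$ is a $\Lambda$-module generated by $\ell$ elements.

The group $\widetilde\cP\cap\cF_1$ consists of the $q$-periodic functions with values in $A$. So it is the image of $\cF_1$ under the operator
\[\sum_{i=0}^{r-1}\sigma^{qi}=\sum_{i=1}^r\binom ri\nabla^{i-1}.\]
For $1\le i\le\ell$ the coefficient $\binom ri$ is divisible by $p^\ell$. Hence
\[\widetilde\cP\cap\cF_1\le\nabla^\ell\cF_1\le\nabla\cA.\]
It follows that the group $\cP_1=\widetilde\cP\cA$ has a $\sigma$-equivariant decomposition
\[\cP_1/\nabla\cA\cong\cP\times\cA/\nabla\cA.\]
Put $\cN_1=\cN\oplus\cA/\nabla\cA$, and define $J_1$ and $X_1$ by the resulting epimorphism $\cP_1\to E\times\cN_1$.

We have $\nabla=(\sigma^{p^j}-1)\nu$, where $\nu=\sum_{0\le i<q/p^j}\sigma^{ip^j}$ acts on $\cA/\nabla\cA$ as $t^{q-p^j}$. Since $q-p^j\ge s$, we get $\nu\cA\le X_1$, and therefore $\nabla\cA\le[X_1,\sigma^{p^j}]$. Modulo $\nabla\cA$, the group $[X_1,\sigma^{p^j}]$ contains $[X,\sigma^{p^j}]\times0$, which contains $J\times0=J_1/\nabla\cA$. Thus $J_1\le[X_1,\sigma^{p^j}]$, and the inductive step is complete.

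Now consider the last step, where $A=K_1/K$, and replace $\cP_1$, $J_1$ and $X_1$ by their full preimages in $T^{\Z/q_1}$. It remains to show that $K^{\Z/q_1}\le[J_1,J_1]$. We use the commutator trick of \cite{NN59}. Let $\delta\colon\Z/q_1\to\Z$ be the characteristic function of $0$ and put $e=\nabla^\ell\delta$. The support of $e$ consists of $\ell+1$ consecutive multiples of $q$, and $e=\pm1$ at both ends. Let $e_1$ be the translate of $e$ by $\ell q$. As $r>2\ell$, the supports of $e$ and $e_1$ have exactly one common point.

For $a,b\in K_1$, the functions $a^e$ and $b^{e_1}$ belong to $J_1$, because they reduce to elements of $\nabla^\ell\cF_1$. Their commutator is supported at the common point, where its value is $[a^{\pm1},b^{\pm1}]$. These values generate $K$. The claim follows by translation.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-deform}]
Let $(V_m,\phi_m,B_m)$ and $s$ be given by Lemma~\ref{lem-lamp}, and put $\Omega=\Gamma/V_m$. Since $\phi_m(V_m)$ is open, there are $j\ge0$ and $u\in U_1\cap V_m^\circ$ with $\phi_m(u)=\sigma^{p^j}$. Apply Lemma~\ref{lem-periodic} to $s$ and $j$, and set
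\[P=\cP\rtimes\langle\sigma\rangle,\qquad\overline P=P/J=E\times(\cN\rtimes\langle\sigma\rangle).\]
An epimorphism $\Lambda^m\to\cN$ makes $\overline P$ a quotient of $E\times L_m$. So the map $V_m\to E$ and $\phi_m$ together define a homomorphism $\overline\psi\colon V_m\to\overline P$. As $B_m\le U$, the induced homomorphism maps $B_m$ onto $(t^s\cN)^\Omega$. Let $\overline\Gamma$ be the quotient of $\Gamma$ by the kernel of this map on $B_m$. Then $\overline\psi$ descends to the image of $V_m$ in $\overline\Gamma$. We define $\Gamma'$ to be the induced extension of $\overline\Gamma$ along $P\to\overline P$, and we denote its $(P,J)$-chart by $(V_m^*,\psi^*,J^\Omega)$. Since $B_m\le B$, we have epimorphisms $\Gamma'\to\overline\Gamma\to\Gamma/B$.

The image of $B_m$ in $\overline\Gamma$ has as preimage a normal subgroup of $\Gamma'$ contained in $U_1'$, which $\widehat{\psi^*}$ identifies with $X^\Omega$. A lift $u^*\in U_1'$ of $u$ preserves each factor of $X^\Omega$, and it acts on the first one as the element $\psi^*(u^*)\in J\sigma^{p^j}$. As $J\le X$, in the first factor we have
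\[J\le[X,X][X,\sigma^{p^j}]=[X,X][X,u^*]\le\Phi(U_1').\]
By normality, $J^\Omega\le\Phi(U_1')$. Also $\overline\Gamma$ is the quotient of $\Gamma$ by a subgroup of $\Phi(U_1)$. Hence $\Gamma'$ is a $U_1$-deformation of $\Gamma$.

The group $P$ has a $(T,K)$-chart with domain $\cP\langle\sigma^q\rangle$ and support $K^{\Z/q}\le J$, given by $f\sigma^{qk}\mapsto f(0)$. Let $(W,\psi,B')$ be its composition with $(V_m^*,\psi^*,J^\Omega)$. Then $B'\le J^\Omega$, which gives (a). Moreover $W\ge[V_m^*,V_m^*]\ge(V')^{(3)}$, and $\psi$ lifts the map to $E$ by construction. This gives (b).

To prove (c), put $\Delta=V/V_m$ and let $\rho\colon V'\to P\wr\Sym(\Delta)$ be induced by $\psi^*$. We have
\[\rho(B')\le J^\Delta=\rho(J^\Omega)\le\Phi(\rho(Y')).\]
The quotient $\rho(Y')/J^\Delta$ is the image of $Y$ under the homomorphism $V\to\overline P\wr\Sym(\Delta)$ induced by $\overline\psi$. This homomorphism is trivial on $U\cap\ker\phi$, and so on $Y$ it factors through $\phi(Y)$. Therefore the map from $Y'$ to the Frattini quotient of $\rho(Y')$ factors through $\phi(Y)/\Phi(\phi(Y))$. It follows that $\rho(H)=\rho(Y')\ge\rho(B')$. Finally, $\ker\rho$ is contained in $(\ker\psi)^v$ for every $v\in V'$.
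\end{proof}

\section{The cohomological dimension}\label{sec-cd}

For $\lambda\in1+p^2\Z_p$ consider the pro-$p$ group
\[\Sigma_\lambda=\langle a,b\mid a^b=a^\lambda\rangle\cong\Z_p\rtimes\Z_p.\]
Every open subgroup of $\Sigma_\lambda$ is again of this form, and every quotient of $\Sigma_\lambda$ of exponent dividing $p^2$ is abelian.

\begin{defn}
A pro-$p$ group $G$ \emph{resolves} a finite quotient $Q$ if the inflation $H^3(Q,\F_p)\to H^3(G,\F_p)$ is zero and every homomorphism $\Sigma_\lambda\to G$ has cyclic image in $Q$. We call $G$ \emph{resolved} if it resolves all its finite quotients.
\end{defn}

If $G$ resolves $Q$, then so does $G/U$ for every sufficiently small open normal subgroup $U$. For the first condition this is the continuity of cohomology, and for the second it follows from the compactness of the set of triples $(a,b,\lambda)$. Every $U$-deformation of $G$ then resolves $Q$ as well.

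\begin{lem}\label{lem-resolved}
Let $G$ be a resolved pro-$p$ group. Then $\cd G\le2$. A non-procyclic subgroup of $G$ has trivial centralizer, normalizes no non-trivial procyclic subgroup, and is not virtually soluble.
\end{lem}

\begin{proof}
We have $H^3(G,\F_p)=0$, so $\cd G\le2$ and $G$ is torsion-free. Every homomorphism $\Sigma_\lambda\to G$ has procyclic image. In particular, two commuting elements generate a procyclic subgroup.

Suppose that $x\ne1$ centralizes a subgroup $H$. In a finite quotient where $x$ survives, every subgroup of order $p$ in the image of $H$ lies in the image of $\langle x\rangle$. So the image of $H$ is cyclic or generalized quaternion. A proper quotient of a generalized quaternion group is not generalized quaternion. Hence, if the second case ever occurs, $H$ is finite and non-trivial, which is impossible. Thus $H$ is procyclic.

Suppose that $H$ normalizes $\langle a\rangle\ne1$, and let $1\ne b\in H$. Then $b^{p^2}$ acts on $\langle a\rangle$ by an element of $1+p^2\Z_p$, so $\langle a,b^{p^2}\rangle$ is procyclic. Therefore $b$ centralizes a non-trivial power of $a$, and hence $a$ itself. By the previous paragraph, $H$ is procyclic.

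Finally, a non-trivial virtually soluble subgroup is infinite, so it has a non-trivial abelian normal subgroup. The latter has non-trivial centralizer and is therefore procyclic. Now the previous paragraph applies.
\end{proof}

\begin{prop}\label{prop-resolved}
Let $\Gamma$ be a finitely generated pro-$p$ group with a $T_0$-chart $(V,\phi,B)$, and let $U\le V$ be an open normal subgroup of $\Gamma$ with $B\le\Phi(U)$. Then there is an epimorphism $G\to\Gamma/B$ that makes $G$ a resolved $U$-deformation of $\Gamma$.
\end{prop}

We first resolve a single finite quotient.

\begin{lem}\label{lem-twist}
Under the same hypotheses, there is an epimorphism $\Gamma_2\to\Gamma/B$ that makes $\Gamma_2$ a $U$-deformation of $\Gamma$, such that $\Gamma_2$ resolves $\Gamma/U$ and has a $T_0$-chart with support in the kernel of $\Gamma_2\to\Gamma/B$.
\end{lem}

\begin{proof}
Write $Q=\Gamma/U=F/R$ with $F$ free pro-$p$ of finite rank. Put $M=R/\Phi(R)$, and let $c\in H^2(Q,M)$ be the class of the extension $F/\Phi(R)$. Since $F$ and $R$ are free, the Hochschild--Serre differential $H^1(Q,M^*)\to H^3(Q,\F_p)$ is surjective. Up to sign it is the cup product with $c$ \cite[Theorem 2.4.4]{NSW08}. Fix an epimorphism of modules $\F_p[Q]^r\to M$. We will cancel $c$ against a class that comes from this free module and vanishes on the groups $\Sigma_\lambda$.

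Let $F_4$ be free pro-$p$ on $x_1,\dots,x_4$, and consider, as in D.~Saltman's examples \cite{Sa84},
\[\Pi=F_4/\Phi(F_4)^p[\Phi(F_4),F_4],\qquad z=[x_1,x_2][x_3,x_4]\in\Pi.\]
The group $\Pi$ has exponent $p^2$, and $[\Pi,\Pi]\cong\bigwedge^2\F_p^4$ is central. Commutators correspond to decomposable vectors, and $z$ is not decomposable. So two elements that commute modulo $\langle z\rangle$ commute in $\Pi$. Consequently, every homomorphism $\Sigma_\lambda\to\Pi/\langle z\rangle$ lifts to $\Pi$.

Put $E=V/U$ and apply Proposition~\ref{prop-deform} with $U_1=U$ and
\[T=(\Pi^r\wr E)\times T_0,\qquad T_1=K_1=(\Pi^r)^E\times T_0.\]
The group $T$ has a $(\Pi^r,\langle z\rangle^r)$-chart with domain $K_1$ and support $(\langle z\rangle^r)^E\times1$, and a $T_0$-chart with domain $T$ and support $1\times[T_0,T_0]$. By composition, the deformation $\Gamma'$ has a $(\Pi^r,\langle z\rangle^r)$-chart $(W_1,\eta,Z)$ with $W_1\le U'$, and a $T_0$-chart that passes to $\Gamma'/Z$. Both supports lie in the kernel of $\Gamma'\to\Gamma/B$, and so in $\Phi(U')$. After factoring out $Z\cap\ker\widehat\eta$, we may assume that $Z\cong\F_p[\Gamma'/W_1]^r$ as a module.

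Put $\Gamma_1=\Gamma'/Z$, and let $\theta\in H^2(\Gamma_1,Z)$ be the class of $\Gamma'$. We claim that every homomorphism $\Sigma_\lambda\to\Gamma_1$ lifts to $\Gamma'$. With $\Omega=\Gamma'/W_1$, the group $\Gamma'$ is the fibre product of $\Gamma_1$ and $\Pi^r\wr\Sym(\Omega)$ over $(\Pi/\langle z\rangle)^r\wr\Sym(\Omega)$. On each orbit, a homomorphism from $\Sigma_\lambda$ to the last group is conjugate, by an element of the base group, to one induced from a point stabilizer. This stabilizer is open in $\Sigma_\lambda$, so its homomorphism to $(\Pi/\langle z\rangle)^r$ lifts to $\Pi^r$. The claim follows.

Since $W_1\le U'$, we have an epimorphism $\pi\colon Z\to\F_p[Q]^r\to M$. Let $\Gamma_2$ be the extension of $\Gamma_1$ by $M$ with class $\pi_*\theta+c$, where $c$ is inflated to $\Gamma_1$. The class $c$ vanishes on $U'/Z$. Hence the preimage of $U'/Z$ in $\Gamma_2$ is isomorphic to $U'/\ker\pi$, and $M=Z/\ker\pi$ lies in its Frattini subgroup. So $\Gamma_2$ is a $U$-deformation of $\Gamma$. The $T_0$-chart of $\Gamma_1$ pulls back to the required chart of $\Gamma_2$.

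In $H^2(\Gamma_2,M)$ we have $c=-\pi_*\theta$. A class in $H^3(Q,\F_p)$ has the form $\beta\cup c$ with $\beta\in H^1(Q,M^*)$, and so it inflates to $-\pi^*\beta\cup\theta$. But $\pi^*\beta=0$, because $\pi$ factors through $\F_p[Q]^r$, whose dual is cohomologically trivial over $Q$. Thus $H^3(Q,\F_p)\to H^3(\Gamma_2,\F_p)$ is zero.

Now take a homomorphism $\Sigma_\lambda\to\Gamma_2$. By the claim, $\theta$ pulls back to zero, and hence so does $c$. This means that $\Sigma_\lambda\to Q$ lifts to $F/\Phi(R)$. Suppose that its image $S\le Q$ is not cyclic, and let $F_S$ be the preimage of $S$ in $F$. An epimorphism $S\to C_p\times C_p$ lifts to a homomorphism from the free group $F_S$ to the Heisenberg group of order $p^3$. This homomorphism maps $R$ into the centre, and so it is trivial on $\Phi(R)$. Then $\Sigma_\lambda$ maps onto a non-abelian group of exponent dividing $p^2$, a contradiction.
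\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-resolved}]
Put $\Gamma_0=\Gamma/B$, and start from $(\Gamma_1,U_1)=(\Gamma,U)$. Suppose that we have an epimorphism $\Gamma_i\to\Gamma_0$ and a $T_0$-chart of $\Gamma_i$ whose support lies in its kernel and whose domain contains $U_i$. After shrinking the support, Lemma~\ref{lem-twist} gives a $U_i$-deformation $\Gamma_{i+1}$ with a compatible epimorphism to $\Gamma_0$. It resolves $\Gamma_i/U_i$ and has a chart supported in the kernel. Choose an open normal subgroup $U_{i+1}\le\Phi(U_i')$ inside the domain of this chart, such that $\Gamma_{i+1}/U_{i+1}$ resolves $\Gamma_i/U_i$.

By Lemma~\ref{lem-limit}, the limit $G$ is a resolved $U$-deformation of $\Gamma$. The images $N_i$ of $\Phi(U_i)$ in $\Gamma_0$ satisfy $N_{i+1}\le\Phi(N_i)$. Therefore $G$ maps onto $\varprojlim\Gamma_0/N_i=\Gamma_0$.
\end{proof}

\section{Covers of finite \texorpdfstring{$p$}{p}-groups}\label{sec-covers}

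We now construct the group $T$ that will be used to make subgroups open.

\begin{prop}\label{prop-cover}
Let $E$ be a non-metabelian finite $p$-group. There are a pro-$p$ group $T$ with open normal subgroups $K_1\le T_1$, a $T_0$-chart $(K_1,\chi,C)$ of $T$ and an integer $n$, such that $T/T_1=E$, the group $[K_1,K_1]$ is open and contains $C$, $\gamma_n(T_1)\le K_1$, and the following holds.

Let $\alpha,\beta\colon H\to T$ be homomorphisms from a pro-$p$ group whose images in $E$ are not metabelian, and assume that $\alpha^{-1}(T_1)=\beta^{-1}(T_1)=H_1$. Then:
\begin{enumerate}[label=\upshape(\alph*)]
\item $\chi\alpha$ maps $\gamma_n(H_1)$ onto $T_0$;
\item if $\alpha$ and $\beta$ induce different homomorphisms to $E$, then $(\chi\alpha,\chi\beta)$ maps $\gamma_n(H_1)$ onto $T_0\times T_0$.
\end{enumerate}
\end{prop}

We divide the proof into two lemmas. Write $E=F/R$ with $F$ free pro-$p$ of finite rank, and put $M=R/\Phi(R)$.

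\begin{lem}\label{lem-first-layer}
Let $\alpha,\beta\colon H\to F/\Phi(R)$ be homomorphisms with non-metabelian images in $E$, and assume that $\alpha^{-1}(M)=\beta^{-1}(M)=H_1$. Then $\dim\alpha(H_1)\ge2$. If $\alpha$ and $\beta$ induce different homomorphisms to $E$, then there are $u,v\in H_1$ such that each of the pairs $(\alpha u,\alpha v)$, $(\beta u,\beta v)$ and $(\alpha u,\beta u)$ is linearly independent in $M$.
\end{lem}

\begin{proof}
Let $x\in F$ have image $\overline x$ of order $p$ in $E$, and put $y=x^p\Phi(R)\in M$. We claim that $\langle\overline x\rangle$ is the only subgroup of order $p$ in the stabilizer of $y$ in $E$. Otherwise, $\overline x$ lies in a subgroup $A\cong C_p\times C_p$ of the stabilizer. The element $x$ belongs to a basis of the preimage $F_A$ of $A$, so there is a derivation $F_A\to\F_p[A]$ sending $x$ to $1$. It induces an $A$-equivariant map $M\to\F_p[A]$ sending $y$ to $1+\overline x+\dots+\overline x^{\,p-1}$. This element is not $A$-invariant, a contradiction.

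A non-metabelian finite $p$-group has at least two subgroups of order $p$. Hence $\alpha(H_1)$ contains two vectors whose stabilizers in $E$ intersect trivially and are both non-trivial. These vectors are linearly independent. So $\dim\alpha(H_1)\ge2$, and no non-trivial element of $E$ fixes $\alpha(H_1)$ pointwise. The same holds for $\beta$.

Suppose that $\beta=k\alpha$ on $H_1$ for some $k\in\F_p$, necessarily non-zero. For $h\in H$ and $w\in H_1$ we get
\[\alpha(w)^{\beta(h)}=k^{-1}\beta(w^h)=\alpha(w^h)=\alpha(w)^{\alpha(h)}.\]
Thus $\alpha(h)$ and $\beta(h)$ have the same image in $E$. So, in the situation of the last statement, $\beta$ is not a multiple of $\alpha$ on $H_1$.

It follows that there is $u$ with $\alpha u$ and $\beta u$ independent. For if not, we could write $\beta u=k_u\alpha u$ whenever $\alpha u\ne0$. Comparing $u$, $u'$ and $uu'$ shows that $k_u=k_{u'}$ when $\alpha u$ and $\alpha u'$ are independent. As $\dim\alpha(H_1)\ge2$, the scalar $k_u$ would be constant, and $\beta$ would be a multiple of $\alpha$. Finally, $H_1$ is not the union of the two proper subgroups $\alpha^{-1}\langle\alpha u\rangle$ and $\beta^{-1}\langle\beta u\rangle$, and we choose $v$ outside both.
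\end{proof}

For $n\ge5$ and $0\le i<(n-2)/2$, consider the commutator of weight $n$
\[w_i(u,v)=\bigl[[v,\underbrace{u,\dots,u}_{i}],[v,\underbrace{u,\dots,u}_{n-2-i}]\bigr].\]
We evaluate it in groups, and also as a Lie bracket in the tensor algebra of $M$.

\begin{lem}\label{lem-functional}
For $n$ large enough there is a linear map $\mu\colon M^{\otimes n}\to\F_p^2$ with the following property. Whenever the pairs $(a,b)$, $(a',b')$ and $(a,a')$ are linearly independent in $M$, the vectors $\bigl(\mu(w_i(a,b)),\mu(w_i(a',b'))\bigr)$ span $\F_p^4$.
\end{lem}

\begin{proof}
Let $\ell=\lceil(n-2)/2\rceil$ be the number of words, and fix $a,b,a',b'$. The elements $[b,a,\dots,a]$ freely generate a free associative algebra. So the $\ell$ tensors $w_i(a,b)$ are linearly independent, and so are the $w_i(a',b')$. Take a basis of $M$ containing $a$ and $a'$. The monomials of $w_i(a,b)$ have at least $n-2$ letters $a$, and those of $w_i(a',b')$ have at least $n-2$ letters $a'$. Since $2(n-2)>n$, all $2\ell$ tensors are linearly independent.

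For a uniformly random $\mu$, the $\ell$ vectors in the statement are therefore independent and uniformly distributed. They lie in a common hyperplane with probability less than $p^{4-\ell}$. There are at most $|M|^4$ quadruples, so it suffices to have $|M|^4p^{4-\ell}<1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-cover}]
Take $n$ and $\mu$ from Lemma~\ref{lem-functional}. Let $I$ be the augmentation ideal of $\F_p[\![R]\!]$ and $D_k=R\cap(1+I^k)$. The group $D_n/D_{n+1}$ embeds in $I^n/I^{n+1}=M^{\otimes n}$, and commutators of weight $n$ go to the corresponding Lie brackets. So $\mu$ gives a homomorphism
\[D_n/D_{n+1}\to\F_p^2=T_0/\Phi(T_0).\]
Let $T$ be the induced extension of $F/D_{n+1}$ along $T_0\to T_0/\Phi(T_0)$, and let $(K_1,\chi,\Phi(T_0)^\Omega)$ be its chart. Thus $K_1$ is the preimage of $D_n/D_{n+1}$. If $T_1$ is the preimage of $R/D_{n+1}$, then $T/T_1=E$ and $\gamma_n(T_1)\le K_1$.

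Given $\alpha$ and $\beta$ as in (b), apply Lemma~\ref{lem-first-layer} to their compositions with $T\to F/\Phi(R)$. By Lemma~\ref{lem-functional}, the images under $(\chi\alpha,\chi\beta)$ of the elements $w_i(u,v)\in\gamma_n(H_1)$ span the Frattini quotient of $T_0\times T_0$. This proves (b). For (a), choose $u,v\in H_1$ with independent images $a,b\in M$, and use the quadruple $(a,b,b,a)$.

Taking $\alpha$ to be the identity, we see that $\chi$ is surjective. So $[K_1,K_1]$ contains the open subgroup $C=[\Phi(T_0),T_0]^\Omega$, and $(K_1,\chi,C)$ is a $T_0$-chart.
\end{proof}

\section{Making subgroups open}\label{sec-open}

\begin{prop}\label{prop-open}
Let $\Gamma$ be a finitely generated pro-$p$ group with a $T_0$-chart, and let $N$ be an open normal subgroup with $\Gamma/N$ non-cyclic. Then $\Gamma$ has an $N$-deformation $\Gamma'$ with a $T_0$-chart such that all members of $\cH(\Gamma',N')$ are open.
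\end{prop}

We call a $T_0$-chart $(V,\phi,B)$ \emph{protected} if the group has another $T_0$-chart with support in $\ker\widehat\phi$. We call it \emph{full} if $\phi(H\cap V)=T_0$ for every $H\in\cH(\Gamma,N)$.

\begin{lem}\label{lem-protect}
A finitely generated pro-$p$ group with a $T_0$-chart has, for every open normal subgroup $N$, an $N$-deformation with a protected $T_0$-chart.
\end{lem}

\begin{proof}
Choose an open normal subgroup $U\le N$ inside the domain $V$, and shrink the support into $\Phi(U)$. Apply Proposition~\ref{prop-deform} with $T=V/U\times T_0\times T_0$ and $K_1=T_1=T_0\times T_0$, and compose with the two projections onto $T_0$.
\end{proof}

The next lemma will be applied twice.

\begin{lem}\label{lem-round}
Let $\Gamma$ and $N$ be as in Proposition~\ref{prop-open}, and assume that $\Gamma$ has a protected $T_0$-chart $(V,\phi,B)$. Then $\Gamma$ has an $N$-deformation $\Gamma'$ with a protected and full $T_0$-chart $(V_1,\xi,B_1)$. If $(V,\phi,B)$ is itself full, then we can also ensure that $\widehat\xi(H)$ is open in $T_0\wr\Sym(\Gamma'/V_1)$ for every $H\in\cH(\Gamma',N')$.
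\end{lem}

\begin{proof}
\emph{Step 1: we may assume that $\Gamma$ is resolved.} Let $(V_2,\phi_2,B_2)$ be a $T_0$-chart with $B_2\le\ker\widehat\phi$. Choose an open normal subgroup $N_1\le N\cap V\cap V_2$ with $\phi(N_1)\le\Phi(T_0)$, and shrink $B_2$ into $\Phi(N_1)$. Proposition~\ref{prop-resolved} gives a resolved $N_1$-deformation mapping onto $\Gamma/B_2$, and the chart $(V,\phi,B)$ is transported to it. Fullness depends only on the homomorphism $V/N_1\to T_0/\Phi(T_0)$ and on the group $\Gamma/N_1$, so it is preserved. The second chart is not needed again.

\emph{Step 2: the choice of a finite quotient.} For $H\in\cH(\Gamma,N)$ put $H_0=(H\cap V^\circ)^{(3)}$. By Lemma~\ref{lem-resolved}, the group $H_0$ is not soluble and has trivial centralizer. For an open normal subgroup $U\le N\cap V^\circ$, the sets
\[\{H\in\cH(\Gamma,N): H_0^{(2)}\le U\},\qquad\{(H,x)\in\cH(\Gamma,N)\times(\Gamma\smallsetminus V^\circ):[H_0,x]\le U\}\]
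are compact. They decrease with $U$, and each of the two families has empty intersection. So we can fix $U$ such that
\begin{equation}\label{eq-U}
\begin{minipage}{0.8\textwidth}
for every $H\in\cH(\Gamma,N)$, the image of $H_0$ in $\Gamma/U$ is not metabelian, and its centralizer is contained in $V^\circ/U$.
\end{minipage}
\end{equation}
In particular, $E=V/U$ is not metabelian. Let $K_*$ be an open normal subgroup of $T_0$ that lies in every subgroup of index at most $|\Gamma:U|$. Put $Y=U\cap\phi^{-1}(K_*)$, choose an open normal subgroup $U_1\le Y$ of $\Gamma$, and shrink $B$ into $\Phi(U_1)$.

\emph{Step 3: the new chart.} Let $T,T_1,K_1,\chi,n$ be given by Proposition~\ref{prop-cover} for $E$. Apply Proposition~\ref{prop-deform} to $T\times T_0$ and its subgroups $T_1\times T_0$ and $K_1\times T_0$. We get a $U_1$-deformation $\Gamma'$ with a chart $(W,\psi,B')$, where $\psi=(\psi_1,\psi_2)$. Composing with the chart of $T$, we obtain a $T_0$-chart
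\[(V_1,\xi,B_1),\qquad V_1=\psi_1^{-1}(K_1),\quad\xi=\chi\psi_1,\quad B_1\le B'.\]
It is protected by the $T_0$-chart coming from the factor $T_0$, whose support lies in $\ker\widehat{\psi_1}$.

Let $H\in\cH(\Gamma',N')$ and $H_0=(H\cap(V')^\circ)^{(3)}$. Since $\Gamma'/U'=\Gamma/U$, property \eqref{eq-U} holds for $H$. By Proposition~\ref{prop-deform}(b), we have $H_0\le W^\circ$, and for every $g\in\Gamma'$ the homomorphism
\[\alpha_g\colon H_0\to T,\qquad h\mapsto\psi_1(h^g),\]
induces the map $h\mapsto h^gU'$ to $E$. So its image in $E$ is not metabelian, and $\alpha_g^{-1}(T_1)=H_0\cap U'$ does not depend on $g$. If $g\notin V'$, then $\alpha_1$ and $\alpha_g$ induce different maps to $E$, by \eqref{eq-U}.

The group $\gamma_n(H_0\cap U')$ is mapped into $K_1$ by every $\alpha_g$. Hence it is contained in $H^*=H\cap V_1^\circ$. Proposition~\ref{prop-cover} now gives
\begin{equation}\label{eq-pairs}
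\xi(H^*)=T_0,\qquad(\xi,\xi_g)(H^*)=T_0\times T_0\quad\text{for all }g\notin V'.
\end{equation}
In particular, the new chart is full.

\emph{Step 4: the coordinates inside $V'$.} From now on we assume that $(V,\phi,B)$ is full. Let $\widetilde H\in\cH(\Gamma,N)$ have the same image as $H$ in $\Gamma/\Phi(U_1)$. Then $\phi(\widetilde H\cap U)$ has index at most $|\Gamma:U|$ in $T_0$, and so $\phi(\widetilde H\cap Y)=K_*=\phi(Y)$. Hence $H\cap Y'$ maps onto $\phi(Y)/\Phi(\phi(Y))$, and Proposition~\ref{prop-deform}(c) gives
\[B_1\le(H\cap V')\cdot\bigcap_{v\in V'}(\ker\xi)^v.\]
Thus, under the homomorphism $V'\to T_0\wr\Sym(V'/V_1)$ induced by $\xi$, the image of $H\cap V'$ contains the image of $B_1$, which is open. The subgroup $H^*$ has finite index in $H\cap V'$, so its image in $T_0^{V'/V_1}$ is open too. Let $X$ be the normal subgroup of $H^*$ consisting of the elements that are trivial in all coordinates from $V'/V_1$ except the first one. Then $\xi(X)$ is an open normal subgroup of $T_0$.

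\emph{Step 5: the remaining coordinates.} We finish with a commutator argument familiar from subdirect products (cf.\ \cite{BHMS09}). Let $g_1,\dots,g_k$ be the elements of the transversal of $V_1$ that lie outside $V'$, and put $X_i=H^*\cap\ker\xi_{g_i}$. By \eqref{eq-pairs}, $\xi(X_i)=T_0$. The subgroup
\[[X,X_1,\dots,X_k]\le X\cap X_1\cap\dots\cap X_k\]
is trivial in every coordinate except the first one. In the first coordinate it is $[\xi(X),T_0,\dots,T_0]$, which is open. Applying this to the conjugates of $H$, we see that $\widehat\xi(H)$ contains an open subgroup of every factor $T_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-open}]
Apply Lemma~\ref{lem-protect}, and then apply Lemma~\ref{lem-round} twice. We get an $N$-deformation $\Gamma'$ with a $T_0$-chart $(V_1,\xi,B_1)$ such that $\widehat\xi(H)$ is open for every $H\in\cH(\Gamma',N')$. Replace $\Gamma'$ by its quotient modulo $\ker\widehat\xi\cap\Phi(N')$. This is still an $N$-deformation with a $T_0$-chart, and now $\widehat\xi$ has finite kernel. Hence every member of $\cH(\Gamma',N')$ is open.
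\end{proof}

\section{The limit groups}\label{sec-proof}

\begin{proof}[Proof of Theorem~\ref{main}]
An epimorphism $\phi\colon\Gamma\to T_0$ gives a $T_0$-chart $(\Gamma,\phi,\Gamma)$. Put $\Gamma_1=\Gamma$ and $U_1=\Phi^n(\Gamma)$. Suppose that we have constructed a group $\Gamma_i$ with a $T_0$-chart and an open normal subgroup $U_i\le\Phi(\Gamma_i)$ such that $\Gamma_i/U_i$ is not cyclic.

Apply Lemma~\ref{lem-twist} to a sufficiently small open normal subgroup of $\Gamma_i$ contained in $U_i$, after shrinking the support. We obtain a $U_i$-deformation $\Delta$ that has a $T_0$-chart and resolves $\Gamma_i/U_i$. Choose an open normal subgroup $N\le U_i'$ of $\Delta$ such that $\Delta/N$ resolves $\Gamma_i/U_i$, and let $\Gamma_{i+1}$ be the $N$-deformation of $\Delta$ given by Proposition~\ref{prop-open}. It is a $U_i$-deformation of $\Gamma_i$ with a $T_0$-chart, and all members of $\cH(\Gamma_{i+1},U_i')$ are open. By Lemma~\ref{lem-robust}, they contain a common open normal subgroup $U_{i+1}$, which we choose inside $N'\cap\Phi(U_i')$.

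Let $G$ be the limit from Lemma~\ref{lem-limit}. It is a $U_1$-deformation of $\Gamma$, so it is finitely generated and $G/\Phi^n(G)\cong\Gamma/\Phi^n(\Gamma)$. It resolves every $\Gamma_i/U_i$, and hence it is resolved. A non-procyclic subgroup of $G$ has non-cyclic image in some $\Gamma_i/U_i$. Since $G$ is a $U_{i+1}$-deformation of $\Gamma_{i+1}$, this subgroup is open by Lemma~\ref{lem-robust}. This proves (2).

As $G$ is not procyclic, Lemma~\ref{lem-resolved} shows that $G$ is not virtually soluble and that $\cd G\le2$. The commutator subgroup of a non-abelian free pro-$p$ group is non-procyclic and of infinite index. So $G$ is not free, by (2), and therefore $\cd G=2$. This proves (1).

To obtain $2^{\aleph_0}$ groups, we insert a binary choice before each step. By Lemma~\ref{lem-protect}, $\Gamma_i$ has a $U_i$-deformation $\Delta_0$ with a protected chart. Shrink the support of the second chart into $\Phi(U_i')$, and let $\Delta_1$ be the quotient of $\Delta_0$ by this non-trivial subgroup. Both groups are $U_i$-deformations with a $T_0$-chart, and $|\Delta_0:\Phi^k(\Delta_0)|\ne|\Delta_1:\Phi^k(\Delta_1)|$ for some $k$. We continue from either of the $\Delta_\epsilon$, with the open normal subgroup $\Phi^k(\Delta_\epsilon)\cap\Phi(U_i')$. The limit then satisfies $|G:\Phi^k(G)|=|\Delta_\epsilon:\Phi^k(\Delta_\epsilon)|$. Hence different sequences of choices give non-isomorphic groups.
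\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-melnikov}]
Apply Theorem~\ref{main} to the free pro-$p$ group of rank $2$. A non-abelian free pro-$p$ subgroup of $G$ would contain a non-procyclic subgroup of infinite index, contradicting (2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-noetherian}]
A given finite $p$-group is a quotient of $F/\Phi^n(F)$ for some $n$ and some non-abelian free pro-$p$ group $F$ of finite rank. Let $G$ be the group constructed above for $\Gamma=F$. It is Noetherian by (2). A non-trivial normal subgroup of an open subgroup of $G$ is not procyclic, by Lemma~\ref{lem-resolved}, and so it is open. Thus $G$ is hereditarily just infinite.

The dimension of a torsion-free $p$-adic analytic pro-$p$ group equals its cohomological dimension \cite{La65,Se65}. If $G$ were analytic, it would have dimension $2$, and so it would be virtually soluble. This contradicts (1).
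\end{proof}

\begin{rem}\label{rem-ambi}
The preprint \cite{Am23} argues for a positive answer to the question of Lubotzky and Mann. The proof of its Lemma 2.5 uses the quotient group $\Phi(G)H/H$, where $H$ is maximal among the subgroups of infinite index. In the groups constructed here, such a subgroup $H$ is procyclic and has procyclic normalizer, by Lemma~\ref{lem-resolved}. So it is not normal in $\Phi(G)H$, and that quotient group is not defined.
\end{rem}

\begin{thebibliography}{BHMS09}

\bibitem[Am23]{Am23} C.~Ambi, \emph{Some characterisations of $p$-adic analytic groups}, arXiv:2301.04837.

\bibitem[BL99]{BL99} Y.~Barnea and M.~Larsen, \emph{A non-abelian free pro-$p$ group is not linear over a local field}, J. Algebra \textbf{214} (1999), 338--341.

\bibitem[BHMS09]{BHMS09} M.~R.~Bridson, J.~Howie, C.~F.~Miller~III and H.~Short, \emph{Subgroups of direct products of limit groups}, Ann. of Math. (2) \textbf{170} (2009), 1447--1467.

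\bibitem[EJ13]{EJ13} M.~Ershov and A.~Jaikin-Zapirain, \emph{Groups of positive weighted deficiency and their applications}, J. Reine Angew. Math. \textbf{677} (2013), 71--134.

\bibitem[GK84]{GK84} F.~Gross and L.~G.~Kov\'acs, \emph{On normal subgroups which are direct products}, J. Algebra \textbf{90} (1984), 133--168.

\bibitem[JS24]{JS24} A.~Jaikin-Zapirain and H.~Souza, \emph{Sylvester domains and pro-$p$ groups}, arXiv preprint, 2024.

\bibitem[Kou]{Kou} E.~I.~Khukhro and V.~D.~Mazurov (eds.), \emph{Unsolved problems in group theory. The Kourovka Notebook}, arXiv:1401.0300.

\bibitem[La65]{La65} M.~Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{26} (1965), 389--603.

\bibitem[LM87]{LM87} A.~Lubotzky and A.~Mann, \emph{Powerful $p$-groups. II. $p$-adic analytic groups}, J. Algebra \textbf{105} (1987), 506--515.

\bibitem[NSW08]{NSW08} J.~Neukirch, A.~Schmidt and K.~Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.

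\bibitem[NN59]{NN59} B.~H.~Neumann and H.~Neumann, \emph{Embedding theorems for groups}, J. London Math. Soc. \textbf{34} (1959), 465--479.

\bibitem[Qu14]{Qu14} C.~Quadrelli, \emph{Bloch--Kato pro-$p$ groups and locally powerful groups}, Forum Math. \textbf{26} (2014), 793--814.

\bibitem[QSV22]{QSV22} C.~Quadrelli, I.~Snopce and M.~Vannacci, \emph{On pro-$p$ groups with quadratic cohomology}, J. Algebra \textbf{612} (2022), 636--690.

\bibitem[RZ10]{RZ10} L.~Ribes and P.~Zalesskii, \emph{Profinite groups}, 2nd ed., Springer, 2010.

\bibitem[Sa84]{Sa84} D.~J.~Saltman, \emph{Noether's problem over an algebraically closed field}, Invent. Math. \textbf{77} (1984), 71--84.

\bibitem[Se65]{Se65} J.-P.~Serre, \emph{Sur la dimension cohomologique des groupes profinis}, Topology \textbf{3} (1965), 413--420.

\bibitem[Ze00]{Ze00} E.~Zelmanov, \emph{On groups satisfying the Golod--Shafarevich condition}, New horizons in pro-$p$ groups, Progr. Math., vol.~184, Birkh\"auser, 2000, pp.~223--232.

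\end{thebibliography}

\end{document}
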